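\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{corom}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{conj}{Conjecture}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Positive entropy forces invariant distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^r$ diffeomorphism ($r>2$) or a smooth flow with positive topological entropy has infinitely many linearly independent invariant distributions. The dimension is arbitrary, and no domination or hyperbolicity is assumed. So the distributional form of a question of Herman and Katok has a negative answer: a system with a unique invariant distribution has zero entropy. In particular, the cohomology-free systems of the Greenfield--Wallach and Katok conjectures have zero entropy and zero Lyapunov exponents.

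We also answer the original question for conservative exponentially mixing diffeomorphisms: they are neither minimal nor uniquely ergodic.

The second proof adapts the flip-flop method of Bochi, Bonatti and D\'\i az.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}

A system with positive entropy has many orbits that behave differently, and it is natural to expect that it has more than one statistical behavior. The following question goes back to discussions between Herman and Katok in the late seventies; see \cite[p.~141]{K80} and \cite{K08}.

\begin{ques}[Entropy vs.\ unique ergodicity]\label{q.1}
Can a smooth diffeomorphism of a closed manifold with positive topological entropy be uniquely ergodic?
\end{ques}

On surfaces the answer is negative, by Katok's horseshoe theorem \cite{K80}. For homeomorphisms it is positive \cite{BCL}. Herman \cite{He} found an analytic diffeomorphism with positive entropy that is minimal, but not uniquely ergodic. Recent work of Lin and Tian \cite{LT} shows that invariant measures are far more flexible in dimension at least three than on surfaces. The difficulty comes from zero Lyapunov exponents, which prevent orbits from being closed or shadowed.

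Unique ergodicity says that every continuous function is a uniform limit of functions cohomologous to constants. For smooth systems there is a finer notion. An \emph{invariant distribution} of $f$ is a distribution $D$ such that $D(\varphi\circ f)=D(\varphi)$ for all test functions $\varphi$. These are the obstructions to approximating $\varphi$ by coboundaries $u\circ f-u$ in the smooth topology. A system is \emph{distributionally uniquely ergodic} if its invariant distributions form a one-dimensional space. Circle diffeomorphisms with irrational rotation number have this property \cite{AK}, and there are examples on manifolds other than tori \cite{AFK}.

\begin{ques}[Entropy vs.\ distributional unique ergodicity]\label{q.2}
Can a smooth diffeomorphism or flow with positive topological entropy be distributionally uniquely ergodic?
\end{ques}

This question bears on a classical conjecture. A $C^\infty$ diffeomorphism $f$, or vector field $X$, is \emph{cohomology-free} if every $\varphi\in C^\infty(M)$ can be written as $u\circ f-u+c$, respectively $Xu+c$, with $u\in C^\infty(M)$ and $c$ constant. Such a system is distributionally uniquely ergodic.

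\begin{conj}[Katok \cite{K01}]\label{c.1}
Every cohomology-free system on a closed connected manifold is smoothly conjugate to a Diophantine translation, or linear flow, on a torus.
\end{conj}

For vector fields this is equivalent to the conjecture of Greenfield and Wallach \cite{GW} on global hypoellipticity; see \cite{CC,Fo}. It is known for flows in dimension three \cite{Fo,Ko,Ma}, when the first Betti number equals the dimension \cite{RR}, and for homogeneous systems \cite{FFR}. To our knowledge, it was not known in general that a cohomology-free system has zero entropy.

We answer Question~\ref{q.2} completely. Throughout, $M$ is a closed Riemannian manifold of dimension $d$.

\begin{theo}\label{t.main}
Consider a $C^r$ diffeomorphism of $M$ with $r>2$, or the flow of a $C^\infty$ vector field on $M$. Let $K$ be a compact invariant set with positive topological entropy. Then there are infinitely many linearly independent invariant distributions supported in $K$.

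Given $s\in(2,3)$, with $s\le r$ in the first case, they can be chosen as invariant bounded functionals on $C^s(M)$.
\end{theo}

The analogous statement for measures is false, since horseshoes contain uniquely ergodic subsets of positive entropy.

\begin{corom}\label{c.free}
A distributionally uniquely ergodic $C^\infty$ diffeomorphism or flow has zero topological entropy. If it is cohomology-free, then moreover
\[
\lim_{|n|\to\infty}\frac1{|n|}\log\max_{x\in M}\|Df^n(x)\|=0,
\]
where $f$ is the diffeomorphism or the time-one map.
\end{corom}

\subsection{Sharper results}

Write $f_*D(\varphi)=D(\varphi\circ f)$. For $C^\infty$ maps the eigenvalue $1$ plays no special role.

\begin{theo}\label{t.eigen}
Let $f$ be a $C^\infty$ diffeomorphism of $M$ and $K$ a compact invariant set with positive topological entropy. For every $z\in\CC\smallsetminus\{0\}$, the equation $f_*D=zD$ has infinitely many linearly independent solutions supported in $K$.
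\end{theo}

Under a hypothesis on the speed of mixing we obtain measures, and thus an answer to Question~\ref{q.1} itself. Let $f$ preserve a probability $\mu$ with positive continuous density. We call $f$ \emph{exponentially mixing} if there are $C,\gamma>0$ such that
\begin{equation}\label{e.mix}
\Big|\int\varphi\,(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|
\le Ce^{-\gamma n}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}
\end{equation}
for all Lipschitz $\varphi,\psi$ and all $n\ge0$. By mollification, using $C^k$ norms instead gives the same notion.

\begin{theo}\label{t.mixing}
Let $f$ be an exponentially mixing $C^2$ diffeomorphism of $M$, and let $U_1,\dots,U_q$ be nonempty open sets. For every sufficiently large $L$ and every sequence $(i_n)_{n\ge0}$ in $\{1,\dots,q\}$, there is a point $w$ with
\[
f^{nL}(w)\in U_{i_n}\quad\text{for all }n\ge0 .
\]
In particular, $f$ is neither minimal nor uniquely ergodic.
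\end{theo}

Here too $f$ may have any number of zero exponents and need not have a dominated splitting. We do not decide Question~\ref{q.1} without the mixing hypothesis, and we do not prove Conjecture~\ref{c.1}.

\subsection{An abstract criterion for the existence of invariant distributions}\label{ss.criterion}

Fix a non-integer $s>1$, let $m=\lfloor s\rfloor$, and let $f$ be a $C^s$ diffeomorphism. We denote by $\|\cdot\|$ the norm of the dual of the H\"older space $C^s(M,\CC)$. The operator $f_*$ is bounded and invertible on this dual.

For $0\le k\le m$, let $V_k(x)$ be the space of functionals that depend only on the $k$-jet at $x$. An element of $V_k(x)\smallsetminus V_{k-1}(x)$ has \emph{order $k$}. The spaces $V_k(x)$ form a vector bundle, on which $f_*$ acts as a continuous linear cocycle. On its fibers, $\|\cdot\|$ is uniformly equivalent to the norm of the coefficients in a finite atlas.

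We call $x$ \emph{regular} if the following holds for all but finitely many $\beta\in\RR$ and all $\eps>0$. There are an $f_*$-invariant splitting $V_m(f^jx)=A_j\oplus B_j$, $j\ge0$, with projections $a_j,b_j$, and a constant $C$, such that
\begin{equation}\label{e.regular}
\begin{aligned}
\|f_*^{\,n-j}a_j\|&\le Ce^{\beta(n-j)+\eps j} &&\text{if } 0\le n\le j,\\
\|f_*^{\,n-j}b_j\|&\le Ce^{\beta(n-j)+\eps j} &&\text{if } 0\le j\le n.
\end{aligned}
\end{equation}
By Oseledets' theorem, almost every point is regular for any ergodic measure: take $A_j$ and $B_j$ to be the sums of the Oseledets spaces with exponents above and below $\beta$.

\begin{defi}[Comb]\label{d.comb}
Let $1\le k\le m$ and $\chi,\lambda>0$. A \emph{comb of type $(k,\chi,\lambda)$} consists of a regular point $x$, a set $Y\subset M$, and \emph{teeth} $J_y\in V_k(y)$ of order $k$, for $y\in Y$, such that:
\begin{enumerate}[label=C\arabic*),ref=C\arabic*]
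\item\label{C1} $\limsup_{n\to+\infty}\frac1n\log d(f^nx,f^ny)\le-\lambda$ for every $y\in Y$;
\item\label{C2} $\lim_{n\to\pm\infty}\frac1n\log\|f_*^nJ_y\|=\chi$ for every $y\in Y$;
\item\label{C3} $Y$ has positive Hausdorff dimension and contains no periodic point.
\end{enumerate}
\end{defi}

The basic example is a piece of stable manifold with an unstable vector attached to many of its points.

\begin{theo}[Abstract criterion]\label{t.criterion}
Suppose that $f$ has a comb of type $(k,\chi,\lambda)$ and that
\begin{equation}\label{e.range}
\chi-(s-k)\lambda<\log|z|<\chi .
\end{equation}
Then there are infinitely many bounded functionals $D$ on $C^s(M,\CC)$ with $f_*D=zD$ whose restrictions to $C^\infty(M,\CC)$ are linearly independent. They are supported in the closure of the union of the orbits of points of $Y$.
\end{theo}

\subsection{Discussion on the methods}

Our starting point for Theorem~\ref{t.mixing} is the flip-flop method of Bochi, Bonatti and D\'\i az \cite{BBD}. They use a family of discs in which the image of each member contains several members. The resulting choices, between contributions of opposite signs, cancel an unwanted growth at all time scales. No orbit has to be closed, which makes the method well suited to zero exponents.

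Theorem~\ref{t.mixing} uses this structure literally. We build a strictly invariant family of unstable discs, in the spirit of the dynamical blenders of \cite{BBD}, such that the image of each disc contains a disc in each $U_i$. Mixing replaces the robust cycle of \cite{BBD}. The use of \eqref{e.mix} on exponentially thin tubes, together with a finite-time center-stable holonomy, is inspired by \cite{DKR}. For partially hyperbolic maps, symbolic factors of this kind were obtained in \cite{HLXY}.

The proof of Theorem~\ref{t.main} loosely resembles the flip-flop method, in that opposite signs cancel a growth. Positive entropy gives many points with different pasts on one stable disc. An orbit must choose among them, but a distribution can use all of them at once, with coefficients of opposite signs. Each tooth of a comb decays in the past and grows in the future. We show that the growth at all future time scales is cancelled by a fixed finite number of linear conditions on the coefficients. Summing along the orbit then gives an invariant distribution.

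Summing a two-sided decaying orbit is a classical way to produce eigenvectors, and our cancellation is a Lyapunov--Perron argument. The closest earlier construction that we know is that of the periodic cycle functionals of Katok and Kononenko \cite{KK} for partially hyperbolic systems. These need a closed loop of stable and unstable segments, and no such loop is known to exist in our setting. A comb lies on a single stable manifold and needs no loop.

\subsection{Organization of the paper}

Section~\ref{s.combs} proves Theorem~\ref{t.criterion}. Section~\ref{s.entropy} produces combs from positive entropy and deduces Theorems~\ref{t.main} and~\ref{t.eigen} and Corollary~\ref{c.free}. Section~\ref{s.mixing}, which is independent of the others, proves Theorem~\ref{t.mixing}. The letter $C$ denotes constants that may change from line to line.

\section{Combs and invariant distributions: proof of Theorem~\ref{t.criterion}}\label{s.combs}

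Fix a comb and a number $z$ satisfying \eqref{e.range}. Choose $\beta'$ and $\beta$ with
\[
\chi-(s-k)\lambda<\beta'<\beta<\log|z|,
\]
such that \eqref{e.regular} holds for $\beta$. Fix $\delta>0$ with
\begin{equation}\label{e.delta}
\delta<\lambda\qquad\text{and}\qquad 2\delta(s-k)<\log|z|-\beta .
\end{equation}

\subsection{Control at all scales}

We first move a tooth to a nearby point, at the price of raising its order.

\begin{lemm}\label{l.taylor}
For all $p,y\in M$ there is a linear map $\pi_{p,y}\colon V_k(y)\to V_m(p)$ such that
\[
\|J-\pi_{p,y}J\|\le C\,d(p,y)^{s-k}\|J\|,
\]
with $C$ independent of $p$, $y$ and $J$.
\end{lemm}

\begin{proof}
Fix a finite atlas of convex charts with bounded derivatives. If $d(p,y)$ is at least a Lebesgue number of the atlas, take $\pi_{p,y}=0$. Otherwise, work in a chart containing both points and let $\pi_{p,y}J(\varphi)=J(T_p\varphi)$, where $T_p\varphi$ is the Taylor polynomial of degree $m$ at $p$. The derivatives of order at most $k$ of $\varphi-T_p\varphi$ at $y$ are bounded by $C\,d(p,y)^{s-k}\|\varphi\|_{C^s}$.
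\end{proof}

Given $y_1,\dots,y_N\in Y$ and $c\in\CC^N$, write
\[
P_n(c)=\sum_{i=1}^Nc_i\,f_*^nJ_{y_i},\qquad n\in\ZZ .
\]
Let $\nu$ be the rank of the bundle $V_m$. It is essential that $\nu$ does not depend on $N$.

\begin{lemm}[Control at all scales]\label{l.control}
There is a subspace $S\subset\CC^N$ of codimension at most $\nu$ such that
\[
\|P_n(c)\|\le Ce^{\beta n}|c|\qquad\text{for all }c\in S\text{ and }n\ge0 .
\]
\end{lemm}

\begin{proof}
For $n\ge0$ define
\[
Q_n(c)=\sum_{i=1}^Nc_i\,\pi_{f^nx,f^ny_i}\big(f_*^nJ_{y_i}\big)\in V_m(f^nx).
\]
By Lemma~\ref{l.taylor}, \eqref{C1}, \eqref{C2} and the choice of $\beta'$,
\begin{equation}\label{e.PQ}
\|P_n(c)-Q_n(c)\|\le Ce^{\beta'n}|c| .
\end{equation}
The \emph{error at scale $j$} is $E_0=Q_0$ for $j=0$, and $E_j=Q_j-f_*Q_{j-1}$ for $j\ge1$. It belongs to $V_m(f^jx)$ and is linear in $c$. Since $P_j=f_*P_{j-1}$, inequality \eqref{e.PQ} gives
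\[
\|E_j(c)\|\le Ce^{\beta'j}|c|.
\]
Moreover $Q_n=\sum_{j=0}^nf_*^{\,n-j}E_j$.

Use \eqref{e.regular} with $\eps<\beta-\beta'$. The series
\[
\Theta(c)=\sum_{j\ge0}f_*^{-j}a_jE_j(c)
\]
converges, because its $j$-th term is at most $Ce^{(\beta'+\eps-\beta)j}|c|$. It defines a linear map $\Theta\colon\CC^N\to V_m(x)$. Let $S$ be its kernel. For $c\in S$ we have
\[
Q_n(c)=\sum_{j\le n}f_*^{\,n-j}b_jE_j(c)-\sum_{j>n}f_*^{\,n-j}a_jE_j(c).
\]
By \eqref{e.regular},
\[
\|Q_n(c)\|\le C|c|\sum_{j\ge0}e^{\beta(n-j)+\eps j+\beta'j}\le Ce^{\beta n}|c| .
\]
Together with \eqref{e.PQ}, this proves the lemma.
\end{proof}

For $c\in S$ define
\begin{equation}\label{e.D}
D_c=\sum_{n\in\ZZ}z^{-n}P_n(c).
\end{equation}
The series converges in norm. For $n\to+\infty$ this follows from Lemma~\ref{l.control}, since $\beta<\log|z|$. For $n\to-\infty$ it follows from \eqref{C2}, since $\log|z|<\chi$. Clearly $f_*D_c=zD_c$, and $D_c$ is supported in the closure of the orbits of $y_1,\dots,y_N$.

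\subsection{Choice of the teeth}

It remains to show that $D_c\ne0$. This needs an argument, because the forward half of \eqref{e.D} converges only thanks to cancellations. We choose teeth to which the forward orbits return slowly.

\begin{lemm}\label{l.teeth}
For every $N$ there are $y_1,\dots,y_N\in Y$ on distinct orbits and $c_0>0$ such that
\[
d(f^ny_j,y_i)\ge c_0e^{-2\delta n}
\]
for all $i,j$ and all $n\ge0$, except when $n=0$ and $j=i$.
\end{lemm}

\begin{proof}
Let $Z$ be the set of points $y$ with $d(f^nx,y)<e^{-\delta n}$ for infinitely many $n\ge0$. Since $\sum_ne^{-\delta nt}<\infty$ for every $t>0$, the set $Z$ has Hausdorff dimension zero. By \eqref{C3}, $Y\smallsetminus Z$ is uncountable, so it contains $N$ points on distinct orbits.

As $\delta<\lambda$, property \eqref{C1} gives, for large $n$,
\[
d(f^ny_j,y_i)\ge e^{-\delta n}-d(f^ny_j,f^nx)\ge e^{-2\delta n}.
\]
The finitely many remaining distances are positive, because the orbits are distinct and not periodic.
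\end{proof}

\subsection{End of the proof}

Take $y_1,\dots,y_N$ as in Lemma~\ref{l.teeth}. Let $c\in S$ and fix an index $i$. We construct smooth functions $\varphi_\eps$ such that
\begin{equation}\label{e.limit}
\lim_{\eps\to0}D_c(\varphi_\eps)=c_i .
\end{equation}

Work in a chart centered at $y_i$. Since $J_{y_i}$ has order $k$, it takes the value $1$ on some homogeneous polynomial of degree $k$. Let $g$ be a smooth function, supported in the unit ball, that equals this polynomial near the origin. Put $\varphi_\eps(w)=\eps^kg(w/\eps)$. Then
\[
J_{y_i}(\varphi_\eps)=1,\qquad\|\varphi_\eps\|_{C^k}\le C,\qquad\|\varphi_\eps\|_{C^s}\le C\eps^{k-s},
\]
and $\varphi_\eps$ is supported within distance $C\eps$ of $y_i$. We split \eqref{e.D} into three parts.

\emph{Negative times.} For $n<0$ we have
\[
|z^{-n}f_*^nJ_{y_j}(\varphi_\eps)|\le C|z|^{-n}\|f_*^nJ_{y_j}\|.
\]
This bound is summable in $n$ and independent of $\eps$. Each term vanishes for small $\eps$, since $f^ny_j\ne y_i$. By dominated convergence, the sum over $n<0$ tends to zero.

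\emph{Short positive times.} By Lemma~\ref{l.teeth}, there is an integer
\[
n(\eps)\ge\frac1{2\delta}\log\frac1\eps-C
\]
such that, among the points $f^ny_j$ with $0\le n<n(\eps)$, only $y_i$ lies in the support of $\varphi_\eps$. These times contribute exactly $c_i$.

\emph{Long positive times.} Put $\sigma=\log|z|-\beta>0$. By Lemma~\ref{l.control}, the times $n\ge n(\eps)$ contribute at most
\[
Ce^{-\sigma n(\eps)}\eps^{k-s}\le C\eps^{\sigma/(2\delta)-(s-k)} .
\]
This tends to zero by \eqref{e.delta}.

So \eqref{e.limit} holds, and $c\mapsto D_c|_{C^\infty}$ is injective on $S$. Since $\dim S\ge N-\nu$ and $N$ is arbitrary, Theorem~\ref{t.criterion} follows.\qed

\section{From positive entropy to combs: proof of Theorems~\ref{t.main} and~\ref{t.eigen}}\label{s.entropy}

\subsection{Existence of combs}

Let $f$ be a $C^s$ diffeomorphism with $s>2$, and let $\mu$ be an ergodic measure with $h_\mu(f)>0$. By Ruelle's inequality, applied to $f$ and $f^{-1}$, the measure $\mu$ has exponents of both signs. Let $\lambda^+$ be the smallest positive exponent and $-\lambda^-$ the largest negative one. We use two classical results.

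\begin{itemize}
\item \emph{Stable manifolds} (Pesin, Ruelle; see \cite{BP}). For $\mu$-almost every $x$, the set
\[
W^s(x)=\Big\{y:\limsup_{n\to+\infty}\tfrac1n\log d(f^nx,f^ny)<0\Big\}
\]
is an injectively immersed $C^1$ submanifold. For its points the upper limit is at most $-\lambda^-$, and its tangent vectors are contracted exponentially.

\item \emph{Entropy and dimension} (Ledrappier--Young \cite[Part II, Theorem C$'$]{LY}). Consider the conditional measures of $\mu$ for a measurable partition subordinate to the stable manifolds. At almost every point they have a pointwise dimension. This dimension is at least $h_\mu(f)/|\lambda_{\min}|>0$, where $\lambda_{\min}$ is the smallest exponent.
\end{itemize}

\begin{prop}\label{p.comb}
Let $R$ be a set of full $\mu$-measure and let $1\le k\le m$. There is a comb of type $(k,k\lambda^+,\lambda^-)$ with $Y\subset R\cap W^s(x)$. For $k=1$ its teeth are derivatives along tangent vectors.
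\end{prop}

\begin{proof}
We first construct the teeth. For $k=1$, let $J_y$ be the derivative along a nonzero vector in the Oseledets space of $\lambda^+$.

For general $k$, the quotient $V_k/V_{k-1}$ is equivariantly isomorphic to the complexified $k$-th symmetric power of $TM$. So $k\lambda^+$ is one of its exponents. The projection $V_k\to V_k/V_{k-1}$ is bounded and equivariant, so it sends each Oseledets space into the one with the same exponent. Being surjective, it sends it onto that space. Hence at almost every $y$ there is $J_y\in V_k(y)$ of order $k$ that satisfies \eqref{C2} with $\chi=k\lambda^+$.

Periodic points have measure zero, because $\mu$ is ergodic and has positive entropy. So, after removing a null set, we may assume that every point of $R$ is regular, is not periodic, and carries a tooth.

For almost every $x\in R$, the conditional measure through $x$ gives full mass to $R$ and has positive pointwise dimension almost everywhere. By the mass distribution principle, $Y=R\cap W^s(x)$ has positive Hausdorff dimension. This gives \eqref{C3}, and the stable manifold theorem gives \eqref{C1}.
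\end{proof}

\subsection{Diffeomorphisms}

By the variational principle, $K$ carries an ergodic measure $\mu$ of positive entropy. We apply Proposition~\ref{p.comb} with $R=K$.

\begin{proof}[Proof of Theorem~\ref{t.main} for diffeomorphisms]
The maps $f$ and $f^{-1}$ have the same invariant distributions, so we may assume that $\lambda^+\le\lambda^-$. Take $k=1$. Since $s>2$,
\[
\lambda^+-(s-1)\lambda^-<0<\lambda^+ .
\]
This is \eqref{e.range} for $z=1$, and Theorem~\ref{t.criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.eigen}]
Choose $k\ge1$ with $k\lambda^+>\log|z|$. Then choose a non-integer $s>k+1$ so large that $k\lambda^+-(s-k)\lambda^-<\log|z|$. Again Theorem~\ref{t.criterion} applies.
\end{proof}

\subsection{Flows}

Let $(f_t)$ be the flow of $X$ and let $f=f_1$. Averaging an $f$-invariant distribution over $t\in[0,1]$ gives a flow-invariant one, but the average could be zero. So we must repeat the proof of \eqref{e.limit} in a flow box.

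\begin{proof}[Proof of Theorem~\ref{t.main} for flows]
Let $\mu$ be an $f$-ergodic measure on $K$ with positive entropy. Reversing time if necessary, assume that $\lambda^+\le\lambda^-$.

The singularities and the periodic orbits of the flow have measure zero. Otherwise, by ergodicity, $\mu$ would be carried by the fixed set of some $f_T$ with $T>0$. The iterates of $f$ are equicontinuous on that set, so the entropy would vanish.

Let $R$ be the set of $f$-recurrent points of $K$ that are neither singular nor periodic for the flow. Take the comb of Proposition~\ref{p.comb} with $k=1$, and write $v_y$ for the vector defining the tooth at $y$. Choose $\beta<0$ and $\delta$ as in Section~\ref{s.combs}, with $z=1$.

\emph{The flow box.} There is $y_*\in Y$ such that every neighborhood of $y_*$ in $W^s(x)$ meets $Y$ in a set of positive dimension. By recurrence, $\|Df^nX(y_*)\|=\|X(f^ny_*)\|$ does not tend to zero. Hence $X(y_*)$ is not tangent to $W^s(x)$.

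Take a flow box $B=(-2t_0,2t_0)\times B'$ centered at $y_*$, with coordinates $(t,w)$ and $X=\partial_t$. Let $p(t,w)=w$. Then $p$ is bi-Lipschitz on a small disc $\Delta\subset W^s(x)$ around $y_*$.

The set
\[
\Pi_n=p\big(B\cap\{f_tx:n\le t\le n+1\}\big)
\]
has a number of points bounded independently of $n$. So the points $y\in\Delta$ with $d(p(y),\Pi_n)<e^{-\delta n}$ for infinitely many $n$ form a set $Z$ of dimension zero. Each flow orbit meets $\Delta$ in a countable set. We can therefore choose $y_1,\dots,y_N\in(Y\cap\Delta)\smallsetminus Z$ on distinct flow orbits.

\emph{The distributions.} For $c$ in the space $S$ of Lemma~\ref{l.control}, put
\[
\bar D_c(\varphi)=D_c\Big(\int_0^1\varphi\circ f_t\,dt\Big).
\]
This functional is bounded on $C^s$, is invariant under the flow, and is supported in $K$. For smooth $\varphi$,
\[
\bar D_c(\varphi)=\int_\RR P_t(\varphi)\,dt,\qquad\text{where}\quad P_t(\varphi)=\sum_jc_j\,d\varphi(Df_tv_{y_j}).
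\]
Moreover $\|P_t\|\le Ce^{\beta t}$ for $t\ge0$.

\emph{The test functions.} Fix $i$. The vector $v_{y_i}$ has a positive exponent, so it is not parallel to $X$. Thus $Dp(v_{y_i})\ne0$. Let $g$ be a smooth function on $\RR^{d-1}$, supported in the unit ball, that coincides near the origin with a linear form taking the value $1$ on $Dp(v_{y_i})$. Let $\xi\in C_c^\infty(-t_0,t_0)$ have integral $1$. Put
\[
\varphi_\eps(t,w)=\eps\,\xi(t)\,g\big((w-p(y_i))/\eps\big).
\]
Then $\|\varphi_\eps\|_{C^1}\le C$ and $\|\varphi_\eps\|_{C^s}\le C\eps^{1-s}$.

The passage of $y_i$ through $B$ that contains time $0$ contributes exactly $c_i$ to $\bar D_c(\varphi_\eps)$. Apart from this passage, none of the $N$ orbits meets the segment $p^{-1}(p(y_i))$. So for every fixed $T$, the rest of the integral over $(-\infty,T]$ tends to zero by dominated convergence.

Fix $\lambda'\in(\delta,\lambda^-)$ and take $T$ large. Suppose that $t\ge T$ and that $f_ty_j$ lies in the support of $\varphi_\eps$. Then $f_tx\in B$, and since $y_i\notin Z$,
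\[
e^{-\delta t}\le|p(f_tx)-p(y_i)|\le\eps+Ce^{-\lambda't}.
\]
This forces $t\ge\delta^{-1}\log(1/\eps)-C$. Therefore the integral over $[T,\infty)$ is at most $C\eps^{|\beta|/\delta-(s-1)}$, which tends to zero by \eqref{e.delta}.

So $\bar D_c(\varphi_\eps)\to c_i$, and $c\mapsto\bar D_c|_{C^\infty}$ is injective on $S$. Since $N$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Cohomology-free systems}

\begin{proof}[Proof of Corollary~\ref{c.free}]
The first assertion follows from Theorem~\ref{t.main}.

Assume that the system is cohomology-free. Write the logarithm of the Jacobian, or the divergence, as a coboundary plus a constant. This gives a smooth positive density that the dynamics multiplies by a constant factor. The factor is $1$, since the total mass is preserved. Hence the unique invariant probability is smooth.

By Pesin's entropy formula \cite{BP}, applied to $f$ and $f^{-1}$, all its exponents vanish. In the case of a flow, every $f$-invariant probability averages to this measure and exponents are constant along flow orbits, so its exponents vanish too. Finally, the growth rate of $\max_x\|Df^{\pm n}(x)\|$ is the supremum of the top exponents of $f^{\pm1}$ over all invariant probabilities. It is therefore zero.
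\end{proof}

\section{From exponential mixing to flip-flop families: proof of Theorem~\ref{t.mixing}}\label{s.mixing}

We construct a family of small unstable discs such that the image under $f^L$ of each member contains a member inside each $U_i$. The discs need not consist of typical points. The main step is to show that most points of \emph{every} disc of the family shadow a typical orbit for $L$ iterates.

\subsection{Charts and constants}

An exponentially mixing diffeomorphism is Bernoulli \cite{DKR}, so it has positive entropy. Hence the number $u$ of positive exponents satisfies $0<u<d$. Fix $\lambda>0$ smaller than all of them.

Write $w=(w^u,w^c)\in\RR^u\times\RR^{d-u}$ and $|w|=\max(|w^u|,|w^c|)$. Let $Q(\rho)$ and $B^u(\rho)$ be the closed balls of radius $\rho$ in $\RR^d$ and $\RR^u$. A \emph{graph} is the graph of a $C^1$ map $\theta$ from a ball of $\RR^u$ to $\RR^{d-u}$ with $\|D\theta\|\le1/10$.

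We use Pesin charts (see \cite{BP} or \cite[Part I, \S2]{LY}). There is $K_0$ with the following property. For each small $\eps>0$, at almost every $z$ there are a number $\ell(z)\ge1$, with $\ell(fz)\le e^\eps\ell(z)$, and a chart $\Phi_z$ defined on $Q(1/\ell(z))$. The chart is the composition of a linear isomorphism with $\exp_z$. Both depend measurably on $z$, and:
\begin{itemize}
\item $K_0^{-1}d(\Phi_zw,\Phi_zw')\le|w-w'|\le\ell(z)\,d(\Phi_zw,\Phi_zw')$;
\item the map $\Phi_{fz}^{-1}\circ f\circ\Phi_z$ is defined on $Q(1/(K_0\ell(z)))$, and its derivative is $\ell(z)$-Lipschitz;
\item its derivative at $0$ is $\diag(A_z,B_z)$, with
\[
\|A_z^{-1}\|\le e^{-\lambda},\qquad\|A_z\|\le K_0,\qquad\|B_z\|\le e^\eps.
\]
\end{itemize}

Choose closed balls $U_i'\subset U_i$ and put $\eta=\min_i\mu(U_i')/100$. Choose
\[
0<\kappa<\min\{\lambda/2,\ \gamma/(3d+5)\},\qquad\eps=\kappa/10,
\]
with $\kappa$ small enough for the charts to exist. Choose $a\in(0,1/10)$ with $(1+4a)^u<1+\eta/2$. Then choose $\omega>0$ small in terms of $a$, $\eta$, $\lambda$ and $d$.

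By Lusin's theorem there are finitely many disjoint compact sets $\Lambda_b$, whose union $\Lambda$ satisfies $\mu(\Lambda)>1-\eta^2/4$, such that:
\begin{itemize}
\item $\ell\le\ell_0$ on $\Lambda$, for some constant $\ell_0$;
\item each $\Lambda_b$ lies in the interior of a chart $\Psi_b$;
\item for $z\in\Lambda_b$, the coordinate change between $\Psi_b$ and $\Phi_z$ has derivative at $z$ as close to the identity as we wish, in terms of $\omega$ and $K_0$.
\end{itemize}
\emph{Coordinates at $z\in\Lambda_b$} will mean $\Psi_b$, translated so that $z$ is the origin. We write $Q_z(\cdot)$ for the corresponding boxes.

From now on $L$ is large, and we use the scales
\[
\rho=e^{-\kappa L},\qquad\sigma=\rho^{3/2},\qquad\delta=\rho^2,\qquad\tau=\rho^3 .
\]
Note that $e^{\eps L}=\rho^{-1/10}$. Constants do not depend on $L$. Put $G=\Lambda\cap f^{-L}\Lambda$.

\subsection{Orbits near a typical segment}

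Let $z\in G$. At times $0$ and $L$ use the coordinates at $z$ and $f^Lz$. At the intermediate times $t$ use the charts $\Phi_{f^tz}$. On $Q(\rho)$, the $t$-th step of $f$ then reads
\[
\diag(A_t,B_t)+\psi_t,\qquad\psi_t(0)=0,\qquad\|D\psi_t\|\le\omega_t,\qquad\sum_{t<L}\omega_t\le\omega .
\]
Indeed, the first and last steps have the small errors allowed by the choice of $\Psi_b$. The others have $\omega_t\le\ell_0\rho^{9/10}$.

A point is \emph{near $z$} if its iterates at times $0,\dots,L$ lie in $Q(\rho)$ in these coordinates. This holds whenever these iterates are within distance $2\sigma$ of those of $z$. The \emph{exit} of such a point is the $u$-coordinate of its $L$-th iterate. Equality of two exits depends only on the chart $\Psi_b$ at time $L$, not on its translation.

\begin{lemm}\label{l.cone}
Let $\Delta_t$ be the difference of the $t$-th iterates of two distinct points near $z$ with the same exit. Then
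\[
|\Delta_t^u|<a|\Delta_t^c|\qquad\text{and}\qquad|\Delta_t|\le2e^{\eps t}|\Delta_0|\qquad\text{for }0\le t\le L.
\]
In particular, the two points do not lie on a common graph.
\end{lemm}

\begin{proof}
Suppose that $|\Delta_t^u|\ge a|\Delta^c_t|$ for some $t<L$. Then
\[
|\Delta_{t+1}^u|\ge(e^\lambda-\omega/a)|\Delta_t^u|\qquad\text{and}\qquad a|\Delta_{t+1}^c|\le(e^\eps+\omega)|\Delta_t^u| .
\]
So the inequality persists up to time $L$. This is impossible, since $\Delta_L^u=0$ and $\Delta_L\ne0$. The first assertion follows, and it gives $|\Delta_{t+1}|\le(e^\eps+\omega_t)|\Delta_t|$.
\end{proof}

\begin{lemm}\label{l.graph}
Let $\Gamma$ be a graph over $B^u(\delta)$, in coordinates at $z$, with $|\theta(0)|\le3\delta$. Then $\Gamma$ contains a disc $\Gamma'$ of points near $z$ such that $f^L\Gamma'$ is a graph over $B^u(\rho/2)$.

The exit map $F_\Gamma\colon\Gamma'\to B^u(\rho/2)$ is a diffeomorphism. Its Jacobian in the $u$-coordinate is $e^{O(\omega)}\prod_{t<L}|\det A_t|$.
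\end{lemm}

\begin{proof}
Put
\[
r_t=\min\{e^{\lambda t/2}\delta,\ \rho/2\},\qquad o_t=3\delta\prod_{j<t}(e^\eps+2\omega_j).
\]
Then $o_t\le6e^{\eps t}\delta\le6r_t$, $o_t\le\rho/2$, and $r_L=\rho/2$.

Assume that at time $t$ we have a graph $\theta_t$ over $B^u(r_t)$ with $|\theta_t(0)|\le o_t$. It lies in $Q(\rho)$. The map induced on $u$-coordinates has derivative within $\omega_t$ of $A_t$, and it sends $0$ to a point of norm at most $\omega_to_t$. So it is injective, and its image contains $B^u((e^\lambda-7\omega)r_t)\supset B^u(r_{t+1})$.

The image over $B^u(r_{t+1})$ has slope at most $(e^\eps/10+\omega)/(e^\lambda-\omega)\le1/10$. Its height at $0$ is at most $(e^\eps+2\omega_t)o_t=o_{t+1}$. This completes the induction. The Jacobian of the $t$-th step is $(1+O(\omega_t))|\det A_t|$.
\end{proof}

\subsection{The family of discs}

\begin{defi}
A point $x\in\Lambda$ is a \emph{center} if $G$ occupies a proportion at least $1-\eta$ of $Q_x(\delta)$, for the Lebesgue measure of the chart. The family $\mathfrak F$ consists of the graphs over $B^u(2\delta)$ with $|\theta(0)|\le\delta$, in coordinates at some center. The subfamily $\mathfrak F_i$ consists of those whose center lies in $U_i'$.
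\end{defi}

For large $L$, the members of $\mathfrak F_i$ are contained in $U_i$. The boxes attached to different $\Lambda_b$ are disjoint, and the density of $\mu$ is almost constant on each box.

By Fubini's theorem, the integral over $x\in\Lambda$ of the proportion of $Q_x(\delta)\smallsetminus G$ is at most $2\mu(M\smallsetminus G)\le\eta^2$. By Markov's inequality, the centers have measure at least $1-2\eta$. In particular,
\begin{equation}\label{e.centers}
\mu(\text{centers in }U_i')\ge98\eta .
\end{equation}

Fix a center $x$ and work in coordinates at $x$. By Fubini's theorem, there is a horizontal disc $H=B^u(2\delta)\times\{w^c\}$ such that the compact set $G_H=G\cap H\cap Q_x(\delta)$ has volume at least $(1-\eta)|B^u(\delta)|$. All volumes on graphs are measured in the $u$-coordinate.

Let $\Gamma$ be a graph over $B^u(2\delta)$ with $|\theta(0)|\le3\delta/2$. For $z\in G_H$, Lemma~\ref{l.graph} applies to the part of $\Gamma$ around $z$. Let $h_\Gamma(z)$ be the point of $\Gamma'$ with the same exit as $z$.

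\begin{lemm}[Finite-time holonomy]\label{l.holonomy}
The set $h_\Gamma(G_H)$ covers a proportion at least $1-2\eta$ of the part of $\Gamma$ over $B^u(\delta)$.
\end{lemm}

\begin{proof}
By Lemma~\ref{l.cone}, the initial difference between $z$ and $h_\Gamma(z)$ satisfies $|\Delta_0|\le4\delta$ and $|\Delta_0^u|\le4a\delta$. The two orbits then stay within distance $Ce^{\eps L}\delta<\sigma$. By the same lemma, $h_\Gamma(z)$ is the only point $w\in\Gamma$ such that
\begin{equation}\label{e.shadow}
d(f^tw,f^tz)\le\sigma\ \text{ for }0\le t\le L,\quad\text{and $w$ has the same exit as }z .
\end{equation}

If $h_\Gamma(z)=h_\Gamma(z')$, then $z'$ is near $z$ and has the same exit. Both points lie on $H$, so $z=z'$. Thus $h_\Gamma$ is injective.

Let $F_H$ and $F_\Gamma$ be the exit maps associated with $z$, and let $z'\in G_H$ be close to $z$. By Lemma~\ref{l.cone}, the point $F_\Gamma^{-1}F_H(z')$ satisfies \eqref{e.shadow} with $z'$ in place of $z$. So $h_\Gamma$ coincides near $z$ with the diffeomorphism $F_\Gamma^{-1}F_H$, whose Jacobian is $e^{O(\omega)}$.

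Hence $h_\Gamma(G_H)$ has volume at least $e^{-O(\omega)}(1-\eta)|B^u(\delta)|$. It lies over $B^u((1+4a)\delta)$. The choices of $a$ and $\omega$ give the conclusion.
\end{proof}

\begin{prop}[Flip-flop property]\label{p.flipflop}
If $L$ is large, then for every $D\in\mathfrak F$ and every $i$, the image $f^L(D)$ contains a member of $\mathfrak F_i$.
\end{prop}

\begin{proof}
Let $x$ be the center of $D$. For $b\in\RR^{d-u}$ with $|b|\le\tau$, let $D_b$ be the vertical translate of $D$ by $b$. Let $T$ be the union of the parts of the $D_b$ over $B^u(\delta)$. Then $\mu(T)\ge C^{-1}\rho^{3d}$. Put
\[
T'=T\cap\bigcup_{|b|\le\tau}h_{D_b}(G_H).
\]
This set is compact, by \eqref{e.shadow}. By Lemma~\ref{l.holonomy} and Fubini's theorem,
\[
\mu(T\smallsetminus T')\le3\eta\,\mu(T).
\]

Let $W$ be the union of the boxes $Q_{x'}(\delta/4)$ over the centers $x'\in U_i'$. Choose Lipschitz functions $\varphi,\psi\colon M\to[0,1]$ such that:
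\begin{itemize}
\item $\varphi$ vanishes outside $T$, $\int\varphi\,d\mu\ge\mu(T)/2$, and $\|\varphi\|_{\rm Lip}\le C/\tau$;
\item $\psi$ vanishes outside $W$, equals $1$ at the centers in $U_i'$, and $\|\psi\|_{\rm Lip}\le C/\delta$.
\end{itemize}
By \eqref{e.mix} and \eqref{e.centers},
\[
\mu(T\cap f^{-L}W)\ge49\eta\,\mu(T)-Ce^{-\gamma L}\rho^{-5}.
\]
Since $\gamma>(3d+5)\kappa$, the right-hand side exceeds $3\eta\,\mu(T)$ for large $L$. So there are $z\in G_H$, a translation $b$, and a center $x'\in U_i'$ with
\[
f^L(h_{D_b}(z))\in Q_{x'}(\delta/4).
\]
The points $x'$ and $f^Lz$ lie in the same piece of $\Lambda$, because their distance tends to zero with $L$.

The points $h_{D_b}(z)$ and $h_D(z)$ are near $z$ and have the same exit. By Lemma~\ref{l.cone}, their initial difference is at most $2\tau$. Their final difference is then at most $4e^{\eps L}\tau<\delta/4$. Therefore $f^L(h_D(z))\in Q_{x'}(\delta/2)$.

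By Lemma~\ref{l.graph}, $f^L(D)$ contains a graph over a ball of radius $\rho/2$ centered at the $u$-coordinate of this point. In coordinates at $x'$, its part over $B^u(2\delta)$ has $|\theta(0)|\le\delta$. This part belongs to $\mathfrak F_i$.
\end{proof}

\subsection{End of the proof}

Let $(i_n)$ be given. By \eqref{e.centers} there is a disc $D_0\in\mathfrak F_{i_0}$. By Proposition~\ref{p.flipflop} there are discs $D_n\in\mathfrak F_{i_n}$ with $D_{n+1}\subset f^L(D_n)$. The compact sets $f^{-nL}(D_n)$ are nested, and any point of their intersection has the required itinerary.

Now take $q=1$ and a ball $U_1$ with $\mu(\overline{U_1})<1$. The set
\[
Y=\{w:f^{nL}w\in\overline{U_1}\text{ for all }n\ge0\}
\]
is nonempty and compact. It has measure zero, because $f^L$ is ergodic. So $\bigcup_{j=0}^{L-1}f^j(Y)$ is a nonempty compact forward invariant set of measure zero. It is a proper subset of $M$, and it carries an invariant probability different from $\mu$. Hence $f$ is neither minimal nor uniquely ergodic. This proves Theorem~\ref{t.mixing}.\qed

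\end{document}
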